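\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\par\nobreak}
\begin{document}
\title{Best approximation by polytopes and affine surface area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Delta(K,N)$ be the least volume of the symmetric difference of a convex body $K$ in $\R^n$ and a polytope with at most $N$ vertices. For the Euclidean unit ball $B$ we show that, up to absolute constants and for all $n$ and $N$,
$$\frac{\Delta(B,N)}{|B|}\asymp\min\Big\{1,\ \frac{1}{\sqrt n\,(N^{\frac{2}{n-1}}-1)}\Big\}.$$
This closes the gap of a factor $n$ between the bounds of B\"or\"oczky and of Ludwig, Sch\"utt and Werner. It also shows that $e^{C\sqrt n}$ vertices suffice, and $e^{c\sqrt n}$ are needed, to approximate the ball within a fixed small fraction of its volume. For every convex body $K$, with no assumption on its boundary, we prove that
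$$\lim_{N\to\infty}\frac{\Delta(K,N)}{\Delta(B,N)}=\Big(\frac{as(K)}{as(B)}\Big)^{\frac{n+1}{n-1}},$$
where $as$ is affine surface area, and that the same holds for inscribed polytopes.
\end{abstract}

\vskip 8mm
The affine surface area of a convex body $K$ in $\R^n$ is
$$as(K)=\int_{\partial K}\kappa(x)^{\frac1{n+1}}\,d\mu(x),$$
where $\kappa$ is the generalized Gaussian curvature and $\mu$ is surface measure. Werner [W] gave general conditions under which a family of bodies $K_t$ recovers $as(K)$, for arbitrary $K$, from the differences $|K|-|K_t|$. One of the reasons given there for wanting such formulas is the role of $as(K)$ in approximation by polytopes.

If $\partial K$ is $C^2$ with positive curvature, the error of best volume approximation by polytopes with $N$ vertices is asymptotic to
\begin{equation}\label{asym}
\tfrac12\,{\rm ldel}_{n-1}\ as(K)^{\frac{n+1}{n-1}}\,N^{-\frac2{n-1}},
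\end{equation}
where ${\rm ldel}_{n-1}$ depends only on $n$. This is due to Ludwig [L1]. For inscribed polytopes the formula, with another constant ${\rm del}_{n-1}$, had been proved by Gruber [Gr]. Two questions about (\ref{asym}) have remained; see [P-S-W] for a survey of the subject.

The first is the size of the constant. For inscribed polytopes, ${\rm del}_{n-1}$ is of order $n$ [G-R-S], [M-S]. For polytopes in arbitrary position with a given number of facets, the corresponding constant is of order $1$ [L-S-W], [K]. For a given number of vertices the known bounds are
$$\frac cn\le{\rm ldel}_{n-1}\le C .$$
The lower bound is due to B\"or\"oczky [B\"o2] and the upper bound to Ludwig, Sch\"utt and Werner [L-S-W]. The latter was obtained by dilating a random inscribed polytope, a method extended to smooth bodies in [G-W]. We show that neither bound is sharp: the true order is $n^{-1/2}$. In fact we determine the error for the ball for every number of vertices.

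The second question is whether smoothness is needed. B\"or\"oczky [B\"o1] removed the assumption of positive curvature for $C^2$ bodies, and Ludwig [L2] treated general convex discs. For random polytopes, Sch\"utt [S2] treated all convex bodies. To our knowledge, (\ref{asym}) was not known for general convex bodies when $n\ge3$. We prove it for polytopes in arbitrary position and for inscribed ones. Best approximating polytopes do not form a monotone family, so the theorem of [W] does not apply to them. We do use its prototype, the floating body formula of [S-W].

\vskip 6mm
We use the following notation. Throughout, $n\ge2$ and $d=n-1$. $B(y,r)$ is the closed Euclidean ball with center $y$ and radius $r$, and $B$ is the unit ball of $\R^n$. We write $|\cdot|$ for volume and for the Euclidean norm, $\sigma$ for the uniform probability on $\partial B$, and $f_0(P)$ for the number of vertices of a polytope $P$. The letters $c,C,C_0,C_1$ denote positive absolute constants, except in the proof of Lemma 10, where they may depend on $n$. We write $X\asymp Y$ if $cY\le X\le CY$.

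The floating body $K_t$ is obtained from $K$ by removing all open half-spaces that cut off volume $t$. By [S-W] (see also [W, Corollary 4]), for every convex body $K$,
\begin{equation}\label{float}
\lim_{t\to0}\ 2\Big(\frac{|B^{n-1}|}{n+1}\Big)^{\frac2{n+1}}\ \frac{|K|-|K_t|}{t^{\frac2{n+1}}}=as(K),
\end{equation}
where $B^{n-1}$ is the unit ball of $\R^{n-1}$.

\head{Definition 1}
{\it For a convex body $K$ in $\R^n$ put
$$\Delta(K,N)=\inf\{|K\triangle P|:\ P\mbox{ a convex polytope},\ f_0(P)\le N\}.$$
$\Delta^i(K,N)$ is the same infimum over the polytopes $P\subseteq K$.}

\head{Theorem 2}
{\it For all $n\ge2$ and $N\ge n+1$,
$$\frac{\Delta(B,N)}{|B|}\asymp\min\Big\{1,\frac{\tau}{\sqrt n}\Big\},\qquad\mbox{where}\quad\tau=\frac1{N^{\frac2{n-1}}-1}.$$}

The following two special cases are immediate.

\head{Corollary 3}
{\it (i) For $N\ge2^n$ we have $\Delta(B,N)\asymp n^{-1/2}N^{-\frac2{n-1}}|B|$.

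\noindent(ii) For $n^{-1/2}\le\varepsilon\le c$, the least $N$ with $\Delta(B,N)\le\varepsilon|B|$ satisfies $\log N\asymp\sqrt n/\varepsilon$.}

\head{Theorem 4}
{\it For every convex body $K$ in $\R^n$,
\begin{align*}
\lim_{N\to\infty}N^{\frac2{n-1}}\Delta(K,N)&=\tfrac12\,{\rm ldel}_{n-1}\ as(K)^{\frac{n+1}{n-1}},\\
\lim_{N\to\infty}N^{\frac2{n-1}}\Delta^i(K,N)&=\tfrac12\,{\rm del}_{n-1}\ as(K)^{\frac{n+1}{n-1}}.
\end{align*}
Moreover ${\rm ldel}_{n-1}\asymp n^{-1/2}$.}

\head{Remarks 5}
(i) For fixed small $\varepsilon$, the number of vertices in Corollary 3 (ii) is subexponential. An inscribed polytope with the same error needs $n^{cn}$ vertices [G-R-S], and any polytope with the same error needs $e^{cn}$ facets [L-S-W].

(ii) By Theorem 4 and the affine isoperimetric inequality, every convex body satisfies $\lim N^{\frac2{n-1}}\Delta(K,N)\le C|K|/\sqrt n$.

(iii) We do not know whether $\sqrt n\ {\rm ldel}_{n-1}$ converges.

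\vskip 6mm
Theorem 2 rests on three lemmas. The first says that a simplex cannot stay too close to a sphere. The other two show that a Gaussian polytope stays as close to a sphere as the first allows. In them, $\lambda=(\lambda_1,\dots,\lambda_n)$ is uniformly distributed on $\{\lambda_i\ge0,\ \sum\lambda_i=1\}$.

\head{Lemma 6}
{\it Let $v_1,\dots,v_n\in\R^n$ be affinely independent, let $D$ be the average of $|v_i-v_j|^2$ over the pairs $i<j$, and let $y=\sum\lambda_iv_i$. Then
$$\E\sum_i\lambda_i|v_i-y|^2\le\frac D2,\qquad
\Prob\big(\big||y|^2-1\big|\le x\big)\le C\Big(\frac{x\,n^{3/2}}D\Big)^{1/2}\quad(x>0).$$}

\head{Lemma 7}
{\it Let $g_1,\dots,g_n$ be standard Gaussian vectors in $\R^d$, independent of each other and of $\lambda$, and let $S$ be their convex hull. Reweight their joint law by a density proportional to ${\rm vol}_d(S)^2$. Then $Z=\sum\lambda_ig_i$ satisfies
$$\Prob\Big(|Z|^2\le2-\frac x{\sqrt n}\Big)\le Ce^{-cx^2}\quad(x\ge0),\qquad\E(|Z|^2-2)_+\le\frac C{\sqrt n}.$$}

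\head{Lemma 8}
{\it If $T^2\ge C_0\sqrt n$, there is a polytope $P$ with
$$f_0(P)\le\Big(1+\frac{C_1T^2}n\Big)^{d/2}\qquad\mbox{and}\qquad|P\triangle B|\le C\,\frac{\sqrt n}{T^2}\,|B|.$$}

For Theorem 4 we compare $K$ locally with a paraboloid. Points of $\R^n$ are written $(y,z)\in\R^d\times\R$, and
$$q(y)=\tfrac12|y|^2,\qquad Q_L=[-L/2,L/2]^d,\qquad\theta=\frac2{n+1}.$$
For $V\subset\R^n$, let $u_V$ be the lower boundary function of ${\rm conv}\,V$. It is $+\infty$ off the projection of ${\rm conv}\,V$.

Call a nonempty set $V$ {\it $\ell$-periodic} if the set of pairs $(y,z-q(y))$, $(y,z)\in V$, is invariant under the translations of $y$ by $\ell{\bf Z}^d$ and consists of finitely many orbits. These translations act on $(y,z)$ by affine maps, so $u_V-q$ is then periodic and bounded. The {\it cost} of $V$ is
$$\ell^{-d}\Big(\int_{Q_\ell}|u_V-q|\,dy+\mbox{number of orbits}\Big).$$
Let $\alpha$ be the infimum of the costs of all periodic sets, and let $\alpha^i$ be the infimum over those contained in $\{z\ge q(y)\}$. Finally put
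$$\Lambda_t(K)=\inf_P\big(|K\triangle P|+t\,f_0(P)\big),$$
and define $\Lambda^i_t(K)$ in the same way with $P\subseteq K$.

\head{Lemma 9}
{\it (i) Let $b>0$ and let $a$ be an affine function with $a\le q+b$ on $B(y_0,5\sqrt b)$ and $a(y_0)\ge q(y_0)-b$. Then $a\le q+b$ everywhere, and $a<q-b$ outside $B(y_0,4\sqrt b)$.

\noindent(ii) Let $V$ be finite or periodic, with $|u_V-q|\le b$ on $B(y_0,5\sqrt b)$. Then $(y_0,u_V(y_0))$ is a convex combination of points of $V$ that lie on the graph of $u_V$ over $B(y_0,4\sqrt b)$.}

\head{Lemma 10}
{\it Let $\varepsilon>0$. For all sufficiently large $L$ and all finite sets $V$,
\begin{align*}
&\int_{Q_L}\min\{|u_V-q|,L^2\}\,dy\\
&\qquad+\#\{(y,z)\in V:\ y\in{\rm int}\,Q_L,\ |z-q(y)|\le L^2/2\}\ \ge\ (\alpha-\varepsilon)L^d.
\end{align*}
If all points of $V$ over $Q_L$ satisfy $z\ge q(y)$, then $\alpha$ may be replaced by $\alpha^i$.}

\head{Lemma 11}
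{\it Let $K$ be a convex body, $L\ge1$, $0<\eta<1$ and $H=nL^2$. Put $W={\rm int}\,Q_L\times(-H,H)$. For all sufficiently small $t>0$ there are affine maps $A_1,\dots,A_m$, each multiplying volume by $1/t$, with the following properties.

\noindent(i) The sets $A_j^{-1}W$ are pairwise disjoint.

\noindent(ii) Inside $Q_{2L}\times[-H,H]$, the body $A_jK$ is the epigraph of a convex function $q_j$ with $|q_j-q|\le\eta$.

\noindent(iii) $|m\,t^{1-\theta}L^d-as(K)|\le\eta$.}

\head{Lemma 12}
{\it For every convex body $K$ we have $\limsup_{t\to0}t^{-\theta}\Lambda_t(K)\le\alpha\,as(K)$. The same holds for $\Lambda_t^i$ with $\alpha^i$.}

\vskip 5mm
\head{Proof of Theorem 2}
For the upper bound put $T^2=n/(C_1\tau)$, so that $(1+C_1T^2/n)^{d/2}=N$. If $T^2\ge C_0\sqrt n$, Lemma 8 gives $\Delta(B,N)\le C\tau|B|/\sqrt n$. Otherwise $\tau/\sqrt n\ge c$, and the trivial bound $\Delta(B,N)\le|B|$ suffices.

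For the lower bound let $f_0(P)\le N$ and $|P\triangle B|=\varepsilon|B|$. We may assume $\varepsilon\le1/100$. Then $0\in{\rm int}\,P$, and the radial function $\rho$ of $P$ satisfies $\int|\rho^n-1|\,d\sigma=\varepsilon$. Hence $|\rho^n-1|\le10\varepsilon$ on a set of measure at least $0.9$. On this set
\begin{equation}\label{good}
\rho^n\ge0.9,\qquad\rho^2\ge0.9,\qquad|\rho^2-1|\le30\varepsilon/n.
\end{equation}

Define $\gamma\in(0,\pi/2)$ by $\sin^d\gamma=1/N$. Then $\tan^2\gamma=\tau$. A spherical cap of angular radius $\gamma$ has measure
$$\frac{\sin^d\gamma}{n|B|}\int_{B^{d}}\frac{dy}{\sqrt{1-|y|^2\sin^2\gamma}}\le\frac{\sin^d\gamma}2=\frac1{2N}.$$
So there is a set of directions of measure at least $0.4$ which satisfy (\ref{good}) and make an angle at least $\gamma$ with every vertex of $P$. Let $U$ be the corresponding subset of $\partial P$. The cone over $U$ with apex $0$ has volume at least $0.36|B|\ge|P|/3$.

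Triangulate $\partial P$ without new vertices. On each simplex, cone volume is proportional to surface measure. Therefore $U$ occupies at least one third of some simplex ${\rm conv}\{v_1,\dots,v_n\}$. For $y=\sum\lambda_iv_i\in U$,
$$|y|=\sum_i\lambda_i\Big\langle v_i,\frac y{|y|}\Big\rangle\le\cos\gamma\sum_i\lambda_i|v_i|\le\cos\gamma\Big(|y|^2+\sum_i\lambda_i|v_i-y|^2\Big)^{1/2}.$$
Thus $\sum\lambda_i|v_i-y|^2\ge\tau|y|^2\ge0.9\tau$ with probability at least $1/3$. The first part of Lemma 6 gives $D\ge\tau/2$. The second part and (\ref{good}) give
$$\frac13\le C\Big(\frac{30\,\varepsilon\sqrt n}D\Big)^{1/2}.$$
Hence $\varepsilon\ge c\tau/\sqrt n$. \hfill$\Box$

\head{Proof of Theorem 4}
We first show that
\begin{equation}\label{lagr}
\lim_{t\to0}t^{-\theta}\Lambda_t(K)=\alpha\,as(K),
\end{equation}
and likewise for $\Lambda^i_t$ and $\alpha^i$. By Lemma 12, only the lower bound is needed.

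Given $\varepsilon$, take a large $L$ as in Lemma 10, and then maps $A_j$ as in Lemma 11. Let $P$ be any polytope. For $y\in{\rm int}\,Q_L$, the vertical line through $y$ meets $A_j(K\triangle P)\cap W$ in a set of length at least
$$\min\{|u_{A_jP}(y)-q_j(y)|,L^2\}.$$
Apply Lemma 10 to the vertices of $A_jP$, raised by $\eta$. If $P\subseteq K$, the raised vertices over $Q_L$ satisfy $z\ge q(y)$, so the inscribed version applies. We obtain
$$|(K\triangle P)\cap A_j^{-1}W|+t\,\#\{\mbox{vertices of $P$ in }A_j^{-1}W\}\ge t(\alpha-\varepsilon-2\eta)L^d.$$
Sum over $j$, use Lemma 11 (i) and (iii), and let $t$, $\eta$, $\varepsilon$ tend to $0$ in this order. This proves (\ref{lagr}).

Now put $a_K=\alpha\,as(K)$, and choose $N_t$ with $\Lambda_t(K)=\Delta(K,N_t)+tN_t$. Suppose that $a_K>0$. For all $s>0$,
$$\Lambda_{st}(K)\le\Lambda_t(K)+(s-1)tN_t.$$
Divide by $t^\theta$, let $t\to0$, and then let $s\to1$ from either side. This gives
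$$N_t\sim\theta a_Kt^{\theta-1},\qquad\Delta(K,N_t)\sim(1-\theta)a_Kt^\theta.$$
Since $\Delta(K,N)$ is monotone in $N$ and $\theta/(1-\theta)=2/d$, it follows that
$$\lim_{N\to\infty}N^{2/d}\Delta(K,N)=(1-\theta)\theta^{2/d}a_K^{\frac{n+1}{n-1}}.$$
This also holds if $a_K=0$. Indeed, for $t=N^{-1/(1-\theta)}$ we then have $N_t\le\Lambda_t/t=o(N)$, so that $\Delta(K,N)\le\Lambda_t=o(N^{-2/d})$. The inscribed case is identical.

Taking $K=B$ identifies the constants with those of [L1] and [Gr]. Finally, $as(B)^{\frac{n+1}{n-1}}=(n|B|)^{1+2/d}\asymp|B|$, so Corollary 3 (i) gives ${\rm ldel}_{n-1}\asymp n^{-1/2}$. \hfill$\Box$

\head{Proof of Lemma 6}
We have $\sum_i\lambda_i|v_i-y|^2=\sum_{i<j}\lambda_i\lambda_j|v_i-v_j|^2$, and $\E\lambda_i\lambda_j=1/(n(n+1))$ for $i\ne j$. This gives the first inequality.

Let $m=\lfloor n/2\rfloor\ge n/3$. By averaging over all matchings, we can number the vertices so that the edges $e_k=v_{2k}-v_{2k-1}$ satisfy $\sum_{k\le m}|e_k|^2\ge mD$. Condition on the sums $s_k=\lambda_{2k}+\lambda_{2k-1}$. Then
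$$y=y_0+\frac12\sum_{k\le m}s_kU_ke_k,$$
where $y_0$ is fixed and the $U_k$ are independent and uniform on $[-1,1]$. The functions $U_k^2-\frac13$ have variance $4/45$. They are orthogonal to each other and to every polynomial of degree at most one in each $U_k$. The coefficient of $U_k^2$ in $|y|^2-1$ is $s_k^2|e_k|^2/4$. Since $\E s_k^4\ge(2/n)^4$, we get
$$\E(|y|^2-1)^2\ge\frac1{180}\sum_{k\le m}|e_k|^4\,\E s_k^4\ge\frac{16\,mD^2}{180\,n^4}\ge\frac{D^2}{36\,n^3}.$$
The inequality of Carbery and Wright [C-W] states that a nonzero polynomial $p$ of degree at most two satisfies
$$\Prob(|p|\le x)\le C(x/\|p\|_2)^{1/2}$$
for the uniform probability on any convex body, with $C$ independent of the dimension. We apply it to $p=|y|^2-1$ on the simplex. \hfill$\Box$

\head{Proof of Lemma 7}
Fix $\lambda$. Choose an orthonormal basis $w_0,\dots,w_d$ of $\R^n$ such that $w_0=n^{-1/2}(1,\dots,1)$ and
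$$\lambda=n^{-1/2}w_0+\beta w_1,\qquad\beta^2=|\lambda|^2-1/n.$$
Before reweighting, the vectors $\xi_k=\sum_i(w_k)_ig_i$ are independent standard Gaussians. Moreover
$$Z=n^{-1/2}\xi_0+\beta\xi_1,\qquad{\rm vol}_d(S)=\frac{\sqrt n}{d!}\,|\det(\xi_1,\dots,\xi_d)|.$$
Integrating out $\xi_2,\dots,\xi_d$ shows that the reweighting leaves the law of $\lambda$ unchanged and gives $(\xi_0,\xi_1)$ the density $|\xi_1|^2/d$ with respect to Gaussian measure. This density has $L^2$-norm at most $\sqrt3$. By the Cauchy--Schwarz inequality, it is enough to prove the tail bound without reweighting.

In that case $|Z|^2$ is distributed as $\chi^2|\lambda|^2$, where $\chi^2$ is an independent chi-square variable with $d$ degrees of freedom. Write $\lambda_i=E_i/\sum E_j$ with independent standard exponentials $E_i$. Let $0\le x\le1$. With probability at least $1-3e^{-cnx^2}$,
$$\chi^2\ge(1-x)d,\qquad\sum E_i^2\ge2(1-x)n,\qquad\sum E_i\le(1+x)n.$$
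The first two are the standard lower tail bound for sums of independent nonnegative variables with finite variance, and the third is Bernstein's inequality. Together they imply $|Z|^2\ge2(1-4x-1/n)$. This proves the tail bound.

Under the reweighted law, $\E|\xi_1|^2=d+2$ and $\E|\lambda|^2=2/(n+1)$. Hence
$$\E|Z|^2=\frac dn+(d+2)\Big(\frac2{n+1}-\frac1n\Big)=2-\frac2n,$$
and so $\E(|Z|^2-2)_+\le\E(2-|Z|^2)_+\le C/\sqrt n$. \hfill$\Box$

\head{Proof of Lemma 8}
Let $\varphi$ be the standard normal density and $\Psi(h)=\int_h^\infty\varphi$. Put
$$M=\frac{nT}{\varphi(T)},\qquad r^2=T^2+2,\qquad\delta=\frac{\sqrt n}{T^2}\le\frac1{C_0}.$$
Let $P$ be the convex hull of a Poisson process in $\R^n$ whose intensity is $M$ times the standard Gaussian measure. We show that, for $C_0$ large, $P/r$ has the required properties with positive probability. We use the Mecke and Blaschke--Petkantschin formulas [Sc-We, Chapters 3 and 7] in the way that is classical for Gaussian polytopes.

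\smallskip
a) {\it $P$ contains $\frac T2B$ with probability at least $3/4$.}
If it does not, then either the process has at most $n$ points, or $n$ of its points span the boundary of an empty open half-space of Gaussian measure at least $\Psi(T/2)$. By the Mecke formula, this has probability at most
$$(n+1)M^ne^{-M}+2M^ne^{-M\Psi(T/2)}.$$
For $C_0$ large we have $M\Psi(T/2)\ge\sqrt M$ and $M\ge e^{C_0\sqrt n/2}$, so the bound is at most $1/4$.

\smallskip
b) {\it The volume error.}
Let $\mathcal F$ be the set of facets $F$ of ${\rm conv}(P\cup\{0\})$ whose hyperplanes have distance $h_F\ge T/2$ from $0$. Put
$$J(g)=\sum_{F\in\mathcal F}\frac{h_F}n\int_Fg(|y|)\,d\mu(y).$$
By polar coordinates, always $J((r/\cdot)^n)\le|rB|$. On the event in a),
\begin{equation}\label{error}
|P\triangle rB|=J\big(|1-(r/\cdot)^n|\big).
\end{equation}
The Mecke and Blaschke--Petkantschin formulas show that $\E J(g)$ is a constant multiple of
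$$\int_{T/2}^\infty h\,\varphi(h)^ne^{-M\Psi(h)}\ \E\Big[{\rm vol}_d(S)\int_Sg\big(\sqrt{h^2+|z|^2}\big)\,dz\Big]dh,$$
where $S$ is the simplex of Lemma 7 before reweighting. Thus
$$\E J(g)=I\cdot\E g(Y),\qquad I=\E J(1),\qquad Y^2=h^2+|Z|^2.$$
Here $Z$ is as in Lemma 7, and $h$ is independent of $Z$, with density proportional to $h\varphi(h)^ne^{-M\Psi(h)}$ on $[T/2,\infty)$.

The variable $s=h^2/2$ has density proportional to $e^{-\psi(s)}$, where $\psi(s)=ns+M\Psi(\sqrt{2s})$. With $s_0=T^2/2$,
$$\psi'(s)=n-\frac{M\varphi(h)}h,\qquad\psi''(s)=n\,\frac Th\,e^{s_0-s}(1+h^{-2}).$$
So $\psi$ is convex, $\psi'(s_0)=0$, and $\psi''\asymp n$ on $[s_0-1,s_0+1]$. The density of $s$ is therefore at most
$$C\sqrt n\exp\big(-cn\min\{|s-s_0|^2,|s-s_0|\}\big),$$
and $\Prob(|h^2-T^2|\ge x/\sqrt n)\le Ce^{-cx}$. Put $X=Y^2-r^2$. Together with Lemma 7 we get
$$\E X_+\le C/\sqrt n,\qquad\Prob(\sqrt n\,X_-\ge x)\le Ce^{-cx}.$$
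Since $Y^2\ge T^2/4$,
$$|1-(r/Y)^n|\le\tfrac12\delta\sqrt n\,X_++\big(e^{2\delta\sqrt n\,X_-}-1\big).$$
For $C_0$ large this gives $\E|1-(r/Y)^n|\le C\delta\le1/2$. In particular $I/2\le I\,\E(r/Y)^n\le|rB|$. By Markov's inequality, the right side of (\ref{error}) is at most $C\delta|rB|$ with probability at least $3/4$.

\smallskip
c) {\it The number of vertices.}
We claim that $4\,\E f_0(P)\le(1+C_1T^2/n)^{d/2}$. If $T^2\le n$, this follows from $\E f_0(P)\le M$ and $\log(4M)\le CT^2$.

Let $T^2\ge n$ and $|x|=\rho$. Take orthogonal axes at $x$, one of them in the direction of $x$. Each of the $2^n$ orthants has Gaussian measure at least $2^{-d}\Psi(\rho)$, and $x\in P$ if every orthant contains a point of the process. By the Mecke formula,
$$\E f_0(P)\le\frac{n|B|}{(2\pi)^{d/2}}\int_0^\infty\rho^dM\varphi(\rho)\min\{1,2^ne^{-2^{-d}M\Psi(\rho)}\}\,d\rho.$$
Substituting $M\Psi(\rho)$ as the variable bounds the integral over $[0,2T]$ by $(2T)^d2^{n+d}$. As $d\le T^2$, the integral over $[2T,\infty)$ is at most $(2T)^dM\varphi(2T)/T\le(2T)^d$. Since $n|B|\le(C/n)^{d/2}$, the claim follows.

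By Markov's inequality, the bound on $f_0(P)$ holds with probability at least $3/4$. So the conclusions of a), b) and c) hold together with probability at least $1/4$. \hfill$\Box$

\head{Proof of Lemma 9}
(i) Write $a(y)-q(y)=\beta-\frac12|y-y_1|^2$. If $|y_1-y_0|>5\sqrt b$, then moving a distance $5\sqrt b$ from $y_0$ towards $y_1$ increases $a-q$ by more than $2b$, which is impossible. Hence $\beta\le b$, and then $|y_1-y_0|\le2\sqrt b$. Both assertions follow.

(ii) Apply (i) to an affine function $a$ supporting $u_V$ at $y_0$. The convex set $\{u_V=a\}$ contains $y_0$ and misses $B(y_0,5\sqrt b)\setminus B(y_0,4\sqrt b)$, so it lies in the smaller ball. The point $(y_0,u_V(y_0))$ is a convex combination of points of $V$ on the graph of $a$. \hfill$\Box$

\head{Proof of Lemma 10}
Suppose that the inequality fails for a sequence $L\to\infty$ and sets $V=V(L)$, and write $u=u_V$. We shall turn a piece of $V$ into a periodic set of cost less than $\alpha$.

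The convex functions $L^{-2}u(L\,\cdot)$ converge to $q$ in measure on $Q_1$, hence uniformly on compact subsets of its interior. Fix a small $\delta>0$ and put $Q'=Q_{(1-\delta)L}$, $Q''=Q_{(1-2\delta)L}$. There are positive integers $\rho=o(L)$ such that $|u-q|\le\rho^2/100$ on $Q'$. For large $L$ the truncation is thus inactive on $Q'$, and $\int_{Q'}|u-q|\le CL^d$.

\smallskip
a) {\it A local scale.}
For $y\in Q''$, let $r(y)$ be the least $r\in[1,\rho]$ such that
$$\max_{B(y,r')}|u-q|\le r'^2/100\qquad\mbox{for all }r'\in[r,\rho].$$
If $r=r(y)>1$, then $|u-q|(y_1)=r^2/100$ for some $y_1\in B(y,r)$.

A convex function $w$ on a ball centered at $y_1$ satisfies
$$2w\big(\tfrac{y_1+y'}2\big)-w(y')\le w(y_1)\le\tfrac12\big(w(y')+w(2y_1-y')\big).$$
Averaging over $y'$ shows that $|w(y_1)|$ is at most $C$ times the mean of $|w|$. Apply this on $B(y_1,cr)$, with $c$ small, to $u$ minus the tangent function of $q$ at $y_1$. It gives
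$$\int_{B(y,2r)}|u-q|\ge c\,r^{d+2}.$$
By Vitali's covering lemma there are disjoint balls $B(y_k,2r(y_k))$, with $r(y_k)>1$, such that every $y$ with $r(y)>1$ lies in some $B(y_k,10r(y_k))$ with $r(y)\le2r(y_k)$. Therefore
\begin{equation}\label{scale}
\int_{Q''}r^2\le L^d+C\sum_kr(y_k)^{d+2}\le CL^d.
\end{equation}

For an even integer $\ell\in[(1-3\delta)L,(1-2\delta)L]$ put $Q^k=Q_{\ell-2k\rho}$. Since $\rho=o(L)$, the number of values of $\ell$ with disjoint shells $Q^0\setminus Q^3$ tends to infinity. By (\ref{scale}) we can choose $\ell$ so that
\begin{equation}\label{shell}
\int_{Q^0\setminus Q^3}r^2=o(L^d).
\end{equation}

\smallskip
b) {\it The periodic set.}
Take the points of $V$ on the graph of $u$ over $Q^1$. Add the points $(y,q(y))$ with $y\in{\bf Z}^d$ in the closure of $Q^0\setminus Q^2$; their number is $o(L^d)$. Let $V^*$ be the $\ell$-periodic extension of this set and $u^*=u_{V^*}$. Every point of $V^*$ satisfies $z\ge q(y)-\rho^2/100$.

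Lemma 9 (ii), with $b=\rho^2/100$, gives $u^*\le u$ on $Q^2$. The added points give $u^*\le q+d/8$ on $Q^0\setminus Q^2$.

Let $y_0\in Q^3$ and let $a$ support $u$ at $y_0$. The points of $V^*$ over $B(y_0,4\sqrt b)$ belong to $V$, so they lie on or above the graph of $a$. So do all the others, by Lemma 9 (i). Hence $u^*=u$ on $Q^3$.

Let $y_0\in Q^0$ and consider the affine function
$$a(y)=q(y)-\tfrac12|y-y_0|^2-r(y_0)^2/100.$$
Every $(y,z)\in V^*$ satisfies $z\ge a(y)$. This is clear for the added points and for $|y-y_0|\ge\rho$. The remaining points lie on the graph of $u$, and for them it follows from the definition of $r(y_0)$. Hence $u^*(y_0)\ge q(y_0)-r(y_0)^2/100$.

We have shown that $|u^*-q|\le r^2/100+d/8$ on $Q^0$ and that $u^*=u$ on $Q^3$. With (\ref{shell}), this gives
$$\alpha(1-3\delta)^dL^d\le\ell^d\,{\rm cost}(V^*)\le(\alpha-\varepsilon)L^d+o(L^d),$$
which is false for small $\delta$. In the inscribed case $V^*\subset\{z\ge q(y)\}$, so the same argument works with $\alpha^i$. \hfill$\Box$

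\head{Proof of Lemma 11}
If $as(K)=0$, take $m=0$. Otherwise fix a small $\eta'>0$. By Aleksandrov's theorem, $\partial K$ has a second order expansion at almost every point. Using Egorov's theorem and a fine partition, choose finitely many disjoint compact sets $F_k\subset\{\kappa>0\}$ which carry all but $\eta/3$ of the integral $as(K)$ and have the following description.

In suitable volume preserving affine coordinates, $K$ coincides near $F_k$ with the epigraph of a convex function $g$. The set $F_k$ is the graph of $g$ over a compact set $E_k$, and for some $r_0>0$,
$$\Big|g(y)-g(y_0)-\langle\nabla g(y_0),y-y_0\rangle-\tfrac12|y-y_0|^2\Big|\le\eta'|y-y_0|^2$$
whenever $y_0\in E_k$ and $|y-y_0|\le r_0$. In these coordinates $\kappa^{1/(n+1)}d\mu=(\det D^2g)^{1/(n+1)}dy$. So, for small $\eta'$, the sum $\sum_k{\rm vol}_d(E_k)$ is within $2\eta/3$ of $as(K)$.

Tile $\R^d$ by cubes of side $Lt^{1/(n+1)}$, and keep those that meet $E_k$. As $E_k$ is compact, their total volume tends to ${\rm vol}_d(E_k)$ as $t\to0$. This gives (iii), where $m$ is the number of cubes kept for all $k$ together.

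In each kept cube choose $y_0\in E_k$. Define $A_j$ by three steps: divide $y$ by $t^{1/(n+1)}$ and $z$ by $t^\theta$; translate the cube to $Q_L$; and subtract from $z$ the affine function of $y$ that turns the quadratic polynomial above into $q$. This map multiplies volume by $1/t$. Property (ii) holds for small $t$ if $4dL^2\eta'\le\eta$.

For the same $k$, the sets $A_j^{-1}W$ lie over disjoint open cubes. For different $k$ they are disjoint when $t$ is small, because they shrink to the disjoint compact sets $F_k$. \hfill$\Box$

\head{Proof of Lemma 12}
Fix an $\ell$-periodic set $V$ of cost at most $\alpha+\varepsilon$, all of whose points lie on the graph of $u_V$. In the inscribed case use $\alpha^i$ and take $V\subset\{z\ge q(y)\}$. Put
$$b=1+\max|u_V-q|,\qquad h=b+1,\qquad R=5\sqrt h.$$
Let $s$ be the volume of the cap $\{q(y)\le z\le h\}$, that is, $s=|B^{n-1}|(2h)^{(n+1)/2}/(n+1)$. Then (\ref{float}) reads
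\begin{equation}\label{wet}
|K\setminus K_{st}|=(h\,as(K)+o(1))\,t^\theta.
\end{equation}
Take $L$ large compared with these constants, $\eta<1$, and maps $A_j$ as in Lemma 11. Raise $V$ by $\eta$. We still have $|u_V-q|\le b$.

Put $Q^k=Q_{L-2kR}$ and $W^k=Q^k\times(-H,H/2)$. Let $V_0$ consist of the points of $V$ over $Q^1$ and the $2^d$ vertices of $Q^1\times\{H/2\}$. By Lemma 9 (ii),
\begin{equation}\label{local}
{\rm conv}\,V_0\supseteq\{(y,z):\ y\in Q^2,\ u_V(y)\le z\le H/2\}.
\end{equation}
We start with the points of all the sets $A_j^{-1}V_0$. In the inscribed case they belong to $K$.

\smallskip
a) {\it Filling the remaining caps.}
Call an open half-space {\it empty} if it contains none of the points chosen so far. As long as some empty half-space cuts a cap of volume $st$ from $K$, choose the centroid of that cap as a new point. This is a version of the greedy selections in [B-L] and [S1]. Denote the successive caps by $D_k$ and their centroids by $x_k$.

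We claim that $D_k$ misses every $A_j^{-1}W^3$. Work in the coordinates given by $A_j$, and suppose that an empty half-space contains a point $(y_0,z_0)\in A_jK\cap W^3$. By (\ref{local}), $z_0<u_V(y_0)$, and the half-space has the form $\{z<a(y)\}$ with $a\le u_V$ on $Q^2$. Lemma 9 (i) applies to $a$. So the part of the cap inside $W$ lies in $\{q(y)-\eta\le z<a(y)\}$. This set is relatively compact in $W$, and its volume is less than $s$ because $b+\eta<h$. By convexity the cap has no points outside $W$. Its volume is thus less than $s$, which proves the claim.

Next, the sets $(1-\omega)x_k+\omega D_k$ with $\omega=1/(n+3)$ are pairwise disjoint. To see this, let $i<k$ and write $D_k=K\cap\{f<1\}$, where $f$ is affine and $\min_Kf=0$. The centroid satisfies $f(x_k)\le n/(n+1)$. If the sets with indices $i$ and $k$ had a common point, then
$$f(x_i)\le f(x_k)+\frac\omega{1-\omega}\le\frac n{n+1}+\frac1{n+2}<1.$$
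This contradicts the emptiness of $\{f<1\}$ at step $k$.

Consequently the process stops after at most $(n+3)^nw/(st)$ steps, where
$$w=\Big|(K\setminus K_{st})\setminus\bigcup_jA_j^{-1}W^4\Big|.$$
Let $P$ be the convex hull of all chosen points. No empty half-space cuts off volume $st$ or more, so $K_{st}\subseteq P$. In the inscribed case $P\subseteq K$.

\smallskip
b) {\it An outer bound for $P$.}
Let $\tilde q_j$ be the largest convex function on $Q_L$ that is at most $q_j$ and has the points of $V_0$ in its epigraph. Then $\tilde q_j\ge q-b$. By Lemma 9 (i), the supporting planes of $q_j$ at points within $\sqrt b$ of $\partial Q_L$ pass below $V_0$. Hence $\tilde q_j=q_j$ near $\partial Q_L$. The set
$$K^+=K\cup\bigcup_jA_j^{-1}\{(y,z):\ y\in Q_L,\ \tilde q_j(y)\le z\le q_j(y)\}$$
is compact, connected and locally convex. By the Tietze--Nakajima theorem it is convex. It contains all chosen points, so $P\subseteq K^+$.

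Let $y_0\in Q^4$ and let $a$ support $u_V$ at $y_0$. The convex set $A_jK^+\cap\{z\le a(y)\}$ contains $(y_0,u_V(y_0))$. By Lemma 9 (i), its part in $W$ lies in $W^3$ and is relatively compact in $W$. Hence the whole set lies in $W^3$. By a), the only chosen points in $W^3$ are points of $V$, and they satisfy $z\ge a(y)$. So $A_jP\subseteq\{z\ge a(y)\}$. With (\ref{local}), this shows that $A_jP$ coincides in $W^4$ with the epigraph of $u_V$.

\smallskip
c) {\it The estimate.}
Inside $W^4$, the set $A_j(K\triangle P)$ has volume at most $\int_{Q^4}(|u_V-q|+\eta)$. Outside the sets $A_j^{-1}W^4$, the set $K\setminus P$ has volume at most $w$, and $P\setminus K$ has volume at most $mth\,{\rm vol}_d(Q_L\setminus Q^4)$. Adding $t$ times the number of chosen points, we obtain
\begin{align}\label{total}
\Lambda_t(K)\le\ &mt\Big[(\alpha+\varepsilon+2\eta)(L+2\ell)^d+2^d+8dRhL^{d-1}\Big]\nonumber\\
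&+\Big(1+\frac{(n+3)^n}s\Big)w.
\end{align}

It remains to bound $w$. For $y_0\in Q^4$, raise the tangent plane of $q$ at $y_0$ by $h-\eta$. The open half-space below it cuts volume at most $s$ from $A_jK$. Hence the points $(y_0,z)$ with $q(y_0)+\eta\le z<q(y_0)+h-\eta$ belong to $A_j(K\setminus K_{st})$. By (\ref{wet}) and Lemma 11 (iii), for $\eta<1/2$,
$$\limsup_{t\to0}t^{-\theta}w\le h\,as(K)-(h-2\eta)\Big(1-\frac{8R}L\Big)^d\big(as(K)-\eta\big).$$
The numbers $\ell$, $h$, $R$ and $s$ depend only on $V$. Divide (\ref{total}) by $t^\theta$ and use Lemma 11 (iii). Then let $t\to0$, $\eta\to0$, $L\to\infty$ and $\varepsilon\to0$, in this order. This proves the lemma. \hfill$\Box$

\end{document}
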